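\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\E}{\mathbb E}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}

\title{A Sixth-Power Directed Grid Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every digraph of directed treewidth at least $g^{6+o(1)}$ contains a cylindrical grid of order $g$ as a butterfly minor. The best previous exponent was $92$~\cite{FP26}. Our exponent equals the one recently obtained by Hajiaghayi~\cite{Haj26} for undirected graphs, which form a special case.

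The main ingredient is a dichotomy for directed flows. Either a flow can be rerouted so that its paths rarely meet, or a dual potential orders its support into a long path of well-linked sets. Combined with a random bundling procedure, this gives a cycle of well-linked sets of almost linear width. Inside that cycle, a pebble-motion argument builds the grid one edge at a time.
\end{abstract}

\section{Introduction}

How large must the directed treewidth of a digraph be before a cylindrical grid appears in it? The \emph{cylindrical grid of order $g$} consists of $g$ concentric directed cycles, crossed by $2g$ disjoint paths that run alternately outward and inward. Let $f(g)$ be the least directed treewidth that forces it as a butterfly minor, that is, by deleting vertices and edges and contracting edges that are the only edge leaving their tail or entering their head. The finiteness of $f$ was conjectured when directed treewidth was introduced~\cite{Reed99,JRST01}, and was proved by Kawarabayashi and Kreutzer~\cite{KK15}. Their theorem underlies packing and routing results for digraphs, and those results inherit its bound.

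\paragraph{The quantitative gap.}
The bound in~\cite{KK15} is not elementary. Hatzel, Kreutzer, Milani, and Muzi reduced it to a tower of height $22$~\cite{HKMM24}. Campos, Ibiapina, Lopes, Nogueira, and Sau gave a polynomial of degree about twenty million~\cite{CILNS26}, and a subsequent preprint gives $O(g^{92}\log^{15}g)$~\cite{FP26}. For undirected graphs, the exponent has fallen from $98$~\cite{CC16} to $9$~\cite{CT21} and recently to $6$~\cite{Haj26}. In both settings the lower bound is $\Omega(g^2\log g)$~\cite{RST94}. We bring the directed exponent down to six.

\begin{theorem}[Sixth-power directed grid theorem]\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$ such that every digraph of directed treewidth at least $Cg^{6+\varepsilon}$ contains the cylindrical grid of order $g$ as a butterfly minor.
\end{theorem}

Replacing each edge of a graph by two opposite edges recovers the exponent of~\cite{Haj26}. Unlike that result, ours is existential, and its lower-order factor is subpolynomial rather than polylogarithmic.

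\paragraph{Closing the cycle first.}
The proofs in~\cite{HKMM24,CILNS26} find a long path of well-linked sets, close it into a cycle, and extract a grid. Each stage multiplies the exponent. We instead close a short cycle at the outset, almost without loss, and do everything else inside it.

\begin{theorem}[A cycle of almost linear width]\label{thm:ring}
For every $\varepsilon>0$ and all sufficiently large $k$, every digraph of directed treewidth at least $k$ has a subdivision that contains a cycle of well-linked sets of width at least $k^{1-\varepsilon}$ and length at least $\log^3k$.
\end{theorem}

\paragraph{Earlier ideas.}
Paths and cycles of well-linked sets come from~\cite{HKMM24}, following the path-of-sets systems of~\cite{CC16}. The use of the Local Lemma when linkages meet sparsely goes back to Reed and Wood~\cite{RW12}. Campos et al.~\cite{CILNS26} order intersections by a clock, and study the permutations realized by runs of clusters using ideas of Atkinson and Beals and of Babai. Lemma~\ref{lem:partition} adapts the clustering potential of~\cite{CC16}, and Lemma~\ref{lem:long} adapts the longest-path rank argument of~\cite{Haj26}. Other borrowed tools are credited where they are used.

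\paragraph{Organization.}
Section~\ref{sec:approach} outlines the proof and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:jumps} builds pieces of the grid in a narrow path of well-linked sets. Sections~\ref{sec:dichotomy} and~\ref{sec:marks} prove the flow dichotomy. Sections~\ref{sec:bundle} and~\ref{sec:ring} prove Theorem~\ref{thm:ring}. Section~\ref{sec:final} chooses the parameters for Theorem~\ref{thm:main}, and Section~\ref{sec:gap} discusses the remaining gap.

\section{Our approach and techniques}\label{sec:approach}

For brevity, a path of well-linked sets is a \emph{tube}, a cycle of well-linked sets is a \emph{ring}, and their clusters are \emph{rounds}.

\subsection{Where the exponent comes from}
We route $g$ disjoint wires through a tube of width $O(g)$ and add the $O(g^2)$ radial edges of the grid one at a time. To join two specified wires, we count the pairs of positions they can occupy. This count grows unless a round preserves a linear order, and order-preserving rounds can be used for sorting. In either case an edge costs $O(g^2)$ rounds on average. Hence we need $O(g^4)$ rounds of width $O(g)$.

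These rounds need not lie in one tube. Suppose the flows in a ring of width $k$ cross about $L$ regions of boundary $g$ per path, and cannot be rerouted to cross fewer. Then each path meets about $gL$ others, so about $k/(gL)$ prescribed pairs can be routed disjointly. On the other hand, there are many disjoint tubes of width $g$ and length $L$. The routing joins $k/(g^2L)$ of them in series, for a total of $k/g^2$ rounds. Thus $k=g^{6+o(1)}$ suffices, whatever the value of $L$.

\subsection{From duality to a long tube}
A region that is highly connected as an undirected graph may offer a directed path no choices. We therefore use two linear programs. The first tries to reroute a flow so that it crosses fewer regions. If it fails, its dual assigns levels to the vertices. The second seeks a flow that rarely descends and that makes a widely spread random choice on many levels. If it also fails, its dual produces a better partition into regions, contrary to our choice of that partition. Finally, a stabilization argument for Markov chains turns the spread choices into well-linked sets.

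\subsection{Constructing the ring}
We first apply the dichotomy at width close to $k$. A tube of that width can be closed by a minimum-cost flow. Otherwise the digraph resembles an expander whose nodes are small regions. We then concentrate flows randomly on a small fraction of the digraph, and independent copies of this construction become the rounds of the ring.

\section{Preliminaries and external ingredients}\label{sec:prelim}

Paths and walks are directed, and disjoint means vertex-disjoint. We subdivide edges freely. This is harmless, because the grid will be obtained from a subdivision of a digraph of maximum degree three.

\paragraph{Asymptotics.}
We let $k\to\infty$ and write $a\ls b$ for $a\le k^{o(1)}b$. A parameter is \emph{large} if it exceeds a sufficiently large quantity of the form $k^{o(1)}$. The parameters $n,s,w,\sigma,K,L,M,N$ are at most $k^{O(1)}$. The factors hidden in a conclusion depend on those hidden in the hypotheses, but not on these parameters. No bound depends on the number of vertices.

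\paragraph{Flows.}
A \emph{flow} $\mu$ is a finite family of walks with nonnegative weights, of total weight $|\mu|$. Each walk begins and ends with a formal \emph{terminal edge} at a formal vertex $\infty$. The load $\mu(e)$ counts the weighted uses of $e$. Inequalities between flows compare loads on all edges, including terminal edges. The \emph{congestion} is the largest load of a real vertex. A flow of congestion $\kappa$ yields $|\mu|/\kappa$ disjoint paths from its starts to its ends.

A \emph{base flow} $c$ has $|c|\ls k$ and congestion $\ls1$, and its loads are multiples of a unit $b_0\ge k^{-O(1)}$. Write $b(X)$ for the $c$-load of the edges with exactly one end in $X$. The walks meeting $X$ weigh at most $b(X)$. The \emph{product flow} between two sets of size $w$ is any flow sending $1/w$ between each ordered pair. We say that $c$ \emph{supports} $T$ if some product flow from $T$ to $T$ is $\ls c$.

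\paragraph{Tubes and rings.}
A set $A$ is \emph{$\alpha$-linked} to $B$ if, for all $A'\subseteq A$ and $B'\subseteq B$, there are at least $\alpha\min\{|A'|,|B'|\}$ disjoint paths from $A'$ to $B'$. For $\alpha=1$ we say \emph{well-linked}. An \emph{$\alpha$-linked tube} of width $w$ and length $\ell$ consists of disjoint digraphs $X_1,\dots,X_\ell$, its \emph{rounds}. Round $X_i$ has $w$ inputs $A_i$ and $w$ outputs $B_i$, and $A_i$ is $\alpha$-linked to $B_i$ in $X_i$. Disjoint \emph{connector} paths, internally disjoint from the rounds, join all of $B_i$ to all of $A_{i+1}$. A \emph{ring} is defined in the same way with cyclic indices. Unless stated otherwise, $\alpha=1$.

A \emph{$t$-router} is a digraph with $t$ inputs and $t$ outputs in which every bijection between them is realized by disjoint paths.

\paragraph{Published results.}
We use the following.
\begin{enumerate}[label=(E\arabic*)]
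\item A digraph of directed treewidth at least $k$ has a set of $\Omega(k)$ vertices that is well-linked to itself. In a digraph of directed treewidth at most $k$, for every vertex weighting, $O(k)$ vertices can be deleted so that each strong component has at most half the weight~\cite{Reed99,JRST01}.
\item For every set $T$ of vertices in a digraph, some set of $O(|T|^3)$ vertices contains a minimum $A$--$B$ vertex separator for all $A,B\subseteq T$. Separators may contain vertices of $T$ (Kratsch and Wahlstr\"om~\cite{KW20}).
\item If vertex supplies can be routed to a set of $w$ sinks with congestion $\kappa$, they can be routed along disjoint in-trees rooted at sinks with congestion $(1+\ln w)\kappa$ (Chen et al.~\cite{CKLRSV07}).
\end{enumerate}
We also use the Erd\H{o}s--Szekeres theorem, the Gale--Shapley theorem, and the Bene\v{s} network, which realizes every permutation of $2^j$ inputs by disjoint paths in $2j-1$ layers of degree two. We use the Local Lemma in this form: if each bad event and the events on which it depends have total probability at most $1/4$, then all bad events can be avoided.

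By (E1), we may pass to a minimal subdigraph with a well-linked set of the required size. We therefore assume throughout that the digraph, and hence each of its subdivisions, has balanced separators as in (E1) of size $k^{O(1)}$.

The next lemma is a fractional form of the cut-matching game of Khandekar, Rao, and Vazirani~\cite{KRV09}. There are successive layers of $K$ points, where $K$ is even and each point has mass one. In a move, we bisect the current layer. For each half, an adversary supplies a \emph{plan} that transports its mass to the next layer, delivering $1/2$ to every point. The plans define a Markov chain.

\begin{lemma}[Mixing game]\label{lem:game}
We can play $O(\log^2K)$ moves with the following guarantee. Declare any transitions of total mass at most $K/200$ to be \emph{fake}. Then at least $90\%$ of the first layer and $90\%$ of the last layer are \emph{good}, in the following sense. Each good pair $(a,b)$ is joined by a random trajectory without fake transitions. Its first half has law at most $12$ times that of the forward chain from $a$, and its second half has law at most $12$ times that of the backward chain from $b$.
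\end{lemma}
\begin{proof}
Let $p_i$ be the vector of probabilities of reaching the current point $i$ from the first points, and let $\Psi=\sum_i\|p_i-\mathbf1/K\|^2$. With positive probability, a Gaussian projection gives numbers $u_i$ with sum zero such that $\sum u_i^2\ge\Psi/2$ and $(u_i-u_j)^2\le O(\log K)\|p_i-p_j\|^2$ for all $i,j$. Bisect at the median $m$ of the $u_i$.

Each new vector is an average of old vectors, and $\Psi$ decreases by the sum of the variances of these averages. Each average draws half its mass from each side of $m$. The projected variances therefore sum to at least $\frac12\sum(u_i-m)^2\ge\Psi/4$, so $\Psi$ decreases by $\Omega(\Psi/\log K)$. After $O(\log^2K)$ moves, all transition probabilities are at least $1/(2K)$.

Play this strategy twice. Call an endpoint good if its trajectory is fake with probability at most $1/12$. A good endpoint is joined to each of at least $2K/3$ middle points by non-fake probability at least $1/(4K)$. Given a good pair, choose a common middle point uniformly.
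\end{proof}

The following labeling is a directed variant of clustering by random shifts~\cite{MPX13}.

\begin{lemma}[Labels]\label{lem:labels}
Let a digraph have nonnegative edge lengths $\lambda$, and let $S$ be a set of $k^{O(1)}$ vertices. There is a random labeling of the vertices by $S\cup\{*\}$ with these properties. A vertex at distance at most $1$ from $S$ has a label in $S$. A vertex labeled $s\in S$ is at distance at most $2$ from $s$. Along any walk $P$, the label changes $O((1+\lambda(P))\log k)$ times in expectation.
\end{lemma}
\begin{proof}
Put $d(*,v)=3/2$ for all $v$, and let $\beta$ be a large constant times $\log k$. Draw independent Gumbel variables $\xi_s$, and give $v$ the label maximizing $\xi_s/\beta-d(s,v)$. Label $s$ then has probability $e^{-\beta d(s,v)}/Z_v$, where $Z_v$ is the sum of these weights.

Increasing one weight can only change the label to that one. Hence increasing the weights changes the label with probability at most the increase in the logarithm of their sum. For an edge $uv$, the weights at $v$ multiplied by $e^{\beta\lambda(uv)}$ dominate those at $u$. So the label changes with probability at most $\beta\lambda(uv)+\ln(Z_v/Z_u)$, and this telescopes along $P$. Finally, condition on the event that all $|\xi_s|<\beta/4$, which has probability at least $1/2$.
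\end{proof}

\begin{lemma}[Boosting]\label{lem:boost}
Let $\alpha\gs1$. An $\alpha$-linked tube of large width $w$ and length $\ell\ge8$ contains a tube of width $\gs w$ and length $\Omega(\ell)$, whose two ends are subsets of the original ends. The same holds for rings.
\end{lemma}
\begin{proof}
Consider three consecutive rounds, and fix $\lfloor\alpha w/8\rfloor$ inputs of the first. Repeatedly link them to outputs not yet covered. After $\ls1$ linkages, half the outputs are covered. By (E3), these outputs lie in disjoint out-trees rooted at the chosen inputs, each serving $\ls1$ outputs. Trees serving fewer than $1/\alpha$ outputs serve at most $w/8$ in total. So $\gs w$ trees serve at least $1/\alpha$ each. Choose such in-trees in the third round symmetrically.

The first set of roots is well-linked to the second. Indeed, take $j$ roots on each side and delete fewer than $j$ vertices, of which $i$ are in the middle round. On each side at least $i+1$ trees survive together with their connectors, and the middle round joins their leaves by $i+1$ disjoint paths. Use the remaining rounds, at least one between successive triples, to link the root sets. Thin to a common width.
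\end{proof}

\section{Jumps in a narrow tube}\label{sec:jumps}

Given disjoint paths, a \emph{jump} is a path from one of them to another that is internally disjoint from all of them. A \emph{schedule} on $x$ wires is a sequence of ordered pairs of distinct elements of $[x]$. A tube \emph{realizes} it if it contains $x$ disjoint, suitably numbered paths from $A_1$ to $B_\ell$, called \emph{wires}, with a jump for each pair, in distinct rounds and in the given order. The \emph{grid schedule} repeats
\[
 (1,2),(2,3),\dots,(g-1,g),\ (g,g-1),\dots,(2,1)
\]
$g$ times. If its wires are closed into $g$ disjoint cycles, then contracting each cycle from the arrival of a radial path to its departure gives the cylindrical grid as a butterfly minor.

A \emph{rigid block} is a digraph in which a linearly ordered set $A$ is well-linked to a linearly ordered set $B$ of the same size, and any two disjoint $A$--$B$ paths have the same order at both ends. A round of width $w$ is \emph{rigid} if it contains a rigid block between at least $w/50$ of its inputs and outputs. The next proof uses a simple case of pebble motion on graphs~\cite{Wilson74,KMS84}.

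\begin{lemma}\label{lem:mobile}
Let $w\ge200x$. A tube of width $w$ with at least $Cx^2e$ nonrigid rounds realizes every schedule of $e$ jumps on $x$ wires, where $C$ is an absolute constant.
\end{lemma}
\begin{proof}
It suffices to produce one prescribed jump, from given starting positions, within $O(x^2)$ nonrigid rounds. For a set $S$ of $x$ connectors after round $t$, consider all routings of the wires onto $S$. Let $R_t(S)$ be the set of ordered pairs of positions that the two prescribed wires can take, and put $r_t=\max_S|R_t(S)|$. Well-linkedness gives $|R_{t+1}(S)|\ge r_t$ for every $S$. Once $r_t=x(x-1)$, we can place the two wires on the ends of any jump of a full linkage in round $t+2$. So it suffices to show that round $t+2$ is rigid whenever $r_{t+2}=r_t<x(x-1)$.

In this situation every linkage from $S$ to $S'$ in that round maps $R_{t+1}(S)$ onto $R_{t+2}(S')$. Fix a full linkage through the round, and call its paths \emph{threads}. Identifying positions with threads, we have $R_{t+1}(S)=R_{t+2}(S)$; call this relation $R(S)$. Let $J$ be the undirected graph on the threads in which adjacent threads are joined by a jump. It is connected. Regard $S$ as a set of pebbles on $J$. Moving a pebble along a jump to a free thread is realized by a linkage, so it preserves $R$, and so does the reverse move. Since $R(S)$ is neither empty nor full, it is not invariant under all permutations of $S$.

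Suppose a spanning tree of $J$ has a vertex $v$ whose branches can be divided into three groups of sizes at least $x$, $x$, and $1$. Move all pebbles into the first group, and transfer them one at a time to the second. Parking a pebble in the third group exchanges it with its successor. Thus all permutations are possible, a contradiction. So no spanning tree has such a vertex.

Fix a spanning tree. The vertices whose branches all have size at most $w-4x$ form a nonempty subtree. One of degree at least three would admit the division above. So they all have degree two, and form a path on at least $w-8x$ vertices. Suppose a vertex $i$ of this path, more than $x+2$ steps from both ends, had another neighbor in $J$, say beyond $i+1$. Exchanging that edge for the edge between $i+1$ and $i+2$ would again give such a division. Hence $J$ contains a path $1,\dots,18y$ of vertices of degree two, where $y=\lfloor w/20\rfloor$.

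Link the inputs of the threads in $(8y,9y]$ to the outputs of those in $(17y,18y]$. Each path crosses the band $(10y,12y]$ upward or the band $(5y,7y]$ downward. So one band is crossed by at least $y/2$ disjoint subpaths that meet no other threads. Let $X'$ consist of these subpaths and the threads of the band. In the direction of crossing, take the inputs of the first $\lfloor y/2\rfloor$ threads and the outputs of the last $\lfloor y/2\rfloor$. They are well-linked in $X'$: for sets of size $j$, deleting fewer than $j$ vertices misses an input thread, a crossing path, and an output thread.

Finally, suppose two disjoint paths in $X'$ reversed their order. Add $j-1$ threads below the band and $x-j-1$ above it. This linkage differs from a sequence of order-preserving pebble moves by the transposition $(j,j+1)$. As $j$ is arbitrary, $R$ would be invariant under all permutations. So $X'$ is a rigid block.
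\end{proof}

\begin{proposition}\label{prop:consumer}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item A tube of width at least $Cg$ and length at least $Cg^2e$ realizes any $e$ consecutive terms of the grid schedule.
\item Suppose one round of a ring contains, between its inputs and outputs, a tube of width at least $Cg^2$ and length at least $Cg^3\log g$. Then this tube contains a $g$-router between its ends, or the ring contains the cylindrical grid of order $g$ as a butterfly minor.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose first that half the rounds are nonrigid. Lemma~\ref{lem:mobile} gives (a). For (b), use two banks of $O(g)$ wires. Realize the successive layers of a Bene\v{s} network by jumps from one bank to the other, alternately. This takes $O(g\log g)$ jumps.

Otherwise, keep every other rigid round and link their rigid blocks through the intervening rounds. We obtain a tube of rigid blocks of width $u\ge w/50$, whose length is a constant fraction of the original. Any linkage in a rigid block has jumps in both directions between consecutive wires. Indeed, a path from the start of the first wire to the end of the last contains a jump from a wire $\le i$ to a wire $>i$, and rigidity prevents it from skipping a wire.

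Each set of connectors induces a permutation of $[u]$. In (b), every such permutation has a monotone subsequence of length $2g$. So does the permutation of a linkage through the rest of the ring, from the last block to the first. Route $2g$ wires along these subsequences, as in~\cite{RRST96}, and realize the grid schedule on the first $g$. After one turn the wires return in the same order or in reverse order. In both cases the first $g$ wires lie on distinct cycles, which proves (b).

For (a), call a permutation \emph{straight} if it has a monotone subsequence of length $g$. We claim that a stretch containing $g^2$ permutations that are not straight can put $g$ wires in any order. Since rigid blocks link any two sets monotonically, only the ranks of the wires matter.

Maintain an initial or final segment of \emph{active} wires that can be put in any order, while the other wires have fixed routes. In each permutation, the two halves of the domain can be matched to the two halves of the range so that both resulting boxes contain at least $\lfloor u/4\rfloor$ points. Route the active wires through one box and the others through the second. To enlarge the segment, activate the adjacent wire. It suffices to bring this wire to every active rank, since its effect on the older active wires can be compensated beforehand.

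Suppose exactly one of the ranks $j,j+1$ is attainable, and the next permutation is not straight. Divide $25g$ points of the active box into five equal columns and five equal rows. Some cell of the middle column has at least $g$ points, so it contains an increasing pair and a decreasing pair. Outside its row, choose $j-1$ points to the left of its column and the remaining active points to the right. The two pairs give routings that differ by the transposition $(j,j+1)$, so the number of attainable ranks increases. This proves the claim.

Split the blocks into maximal runs joined by straight permutations, and group the runs into consecutive batches of $g^2+1$, the last possibly smaller. Use the longest run in every second batch, choosing the better parity. These runs contain an $\Omega(g^{-2})$ fraction of the blocks. The intervening batches sort the wires, and each block of a chosen run supplies one jump.
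\end{proof}

\section{Shallow flows and marked flows}\label{sec:dichotomy}

A set is \emph{$n$-small} for a base flow if it is contained in a set $X$ with $b(X)\ls n$. The flow is \emph{$(n,L)$-shallow} if the vertices can be partitioned into $n$-small parts with $\sum b(X)\ls kL$. The opposite outcome is the following.

\begin{definition}\label{def:marked}
Suppose every vertex has a level in an interval of length $O(M)$. A set of $k^{O(1)}$ vertices, the \emph{gates}, have half-integer levels, and the other vertices have integer levels. A gate on a walk is a \emph{cut} if the walk is lower at all earlier times and higher at all later times. A \emph{mark} is a designated subwalk between two cuts whose levels differ by one. Let $y(a,b)$ be the weight of the marks from $a$ to $b$. A flow of value $\ls k$ and congestion $\ls1$ is \emph{$(\sigma,M)$-marked} if
\[
 |y|\gs kM,\qquad y(a,b)\ls y(a,\cdot)\,y(\cdot,b)/\sigma .
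\]
\end{definition}

For the last inequality, it suffices that $y(a,b)\ls h(a)h(b)/\sigma$ for some $h$ with $\sum h\ls kM$. Indeed, repeatedly unmark everything starting, or ending, at a gate $a$ where this weight is below $h(a)|y|/(4\sum h)$, with $|y|$ its original value. At least half the marks remain.

\begin{lemma}[An extremal partition]\label{lem:partition}
Let $c$ be a base flow and let $n$ be large. There is a partition into parts $X$ with $b(X)\le n$ that has the following properties. Let $Z$ be the set of edges between parts, and let $b_X(U)$ be the load of the boundary edges of $X$ with an end in $U\subseteq X$.
\begin{enumerate}[label=(\roman*)]
\item The edges between $U$ and $X\setminus U$ have load at least $\alpha\min\{b_X(U),b_X(X\setminus U)\}$, where $\alpha=\Omega(1/\log k)$.
\item If $b(W)\le n/2$, the edges of $Z$ with both ends in $W$ have load at most $4b(W)$.
\end{enumerate}
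\end{lemma}
\begin{proof}
Put $F(b)=b\bigl(1+\log(b/b_0)/\log(n/b_0)\bigr)$ and $F(0)=0$. On the possible values of $b$, its difference quotients lie in $[1,3]$. Among partitions with all $b(X)\le n$, minimize $\sum F(b(X))$. Splitting a part along a cut of load $x$, whose smaller side has boundary share $b_1$, changes the sum by at most $6x-\Omega(b_1/\log k)$. This gives (i).

For (ii), call $X$ bad if $b(X\setminus W)>b(X)$, and let $W'$ be $W$ minus the bad parts. For bad $X$, the quantity $b_X(X\cap W)$ is less than the load between $X\cap W$ and $X\setminus W$. These quantities therefore sum to at most $b(W)$. So $b(W')\le2b(W)$, and the $Z$-load $z$ inside $W'$ is at least that inside $W$ minus $b(W)$.

Make $W'$ a new part. No old boundary increases, and their sum decreases by at least $2z-b(W)$. The new part costs at most $4b(W)$. Minimality gives $z\le\frac52b(W)$.
\end{proof}

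Put $\rho=2^{-\lceil(\log k)^{2/3}\rceil}$.

\begin{lemma}[Rerouting]\label{lem:reroute}
Let $c,n,Z$ be as above, let $L$ be large, and let $\gamma\gs1$. Let $\mu\le c$ be a flow with $|\mu|\gs k$. Then one of the following exists.
\begin{enumerate}[label=(\alph*)]
\item A flow $\nu\le c$ of value $(1-\gamma)|\mu|$, at most $\mu$ on terminal edges, with $\sum_{e\in Z}(\nu(e)-\rho c(e))_+\le kL$.
\item A $(\sigma,M)$-marked flow that is at most $c$, with $\sigma\gs n$ and $M\gs L$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The levels.}
Let $\nu$ minimize the sum in (a), and suppose the minimum exceeds $kL$. Take an optimal dual potential $\varphi$ for this minimum-cost flow problem, equal to $0$ at the source and $\Phi$ at the sink. We may truncate it to $[0,\Phi]$. Let $\Delta(e)$ be its increase along $e$. Put $\omega=\min\{\Delta_+,1\}$ on $Z$ and $\omega=0$ elsewhere. Let $\Omega=\sum c\,\omega$, and let $P$ be the capacity-weighted sum of $\Delta_+-\omega$. Duality and the existence of $\mu$ give
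\[
 (1-\gamma)|\mu|\Phi-P-\rho\Omega>kL,\qquad |\mu|\Phi\le P+\Omega .
\]
Thus $\Phi\gs L$, $\Omega\ge\gamma|\mu|\Phi$, and $P+\Omega\ls k\Phi$. Each walk descends by at most $\Phi$ more than it ascends, so $\sum c|\Delta|\ls k\Phi$ over the real edges. By complementary slackness, $\Delta\ge0$ on the support of $\nu$, and $\nu\ge\rho c$ wherever $\omega>0$. Hence $\sum\nu\omega\gs k\Phi$.

Choose $M\gs L$, with $M\le L$, so that $\tau=\Phi/M$ is large. Round $\varphi/\tau$ to integer levels using a random offset. Subdivide every edge by one gate for each half-integer that it passes. Each gate is \emph{forward} or \emph{backward} according to the direction of its edge. For some offset, the gates have total $c$-load $\ls kM$.

Cut the walks of $\nu$ into \emph{segments} at the gates. A segment accumulates at most $\tau$ of $\omega$ on unsubdivided edges. Subdivided edges contribute $\ls kM$ to $\sum\nu\omega$. So the segments have total $\omega$-weight $\gs kM\tau$.

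\emph{The second program.}
Consider circulations through $\infty$ that are at most $c$. We may designate subpaths that join two forward gates and have no interior gate. The designated weight from $a$ to $b$ is limited to $c(a)c(b)/\sigma$. Maximize the designated weight minus four times the load on backward gates. Let $\epsilon\gs1$ be sufficiently small.

Suppose the optimum is at least $\epsilon kM$, and decompose the solution into walks. A designated subpath at level $j$ is a mark unless its walk uses a backward gate at $j\pm\frac12$. A walk crosses a half-integer forward at most once more than it crosses it backward. So at most four designated subpaths per backward gate fail to be marks. The marks weigh at least $\epsilon kM$, and the observation after Definition~\ref{def:marked} gives (b).

\emph{A better part.}
Suppose the optimum is smaller. Duality gives a potential $\psi$ and nonnegative $\lambda,\pi$ with
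\[
 \sum_e\lambda(e)c(e)+\sum_{a,b}\pi(a,b)c(a)c(b)/\sigma<\epsilon kM .
\]
Along an edge $e$, the potential $\psi$ rises by at most $\lambda(e)$, or by at most $\lambda(e)+4$ if $e$ enters a backward gate. Every eligible subpath $Q$ from $a$ to $b$ satisfies
\begin{equation}\label{eq:dual}
 \lambda(Q)+\pi(a,b)\ge1+\psi(b)-\psi(a).
\end{equation}
Both $c$ and $\nu$ are circulations through $\infty$, and $\nu$ has no backward gates. So the total variation of $\psi$ is $\ls kM$ along $c$ and at most $2\epsilon kM$ along $\nu$. Round $\psi$ to intervals of length $1/4$, with a suitable offset. The levels and these intervals define \emph{cells}, of total boundary $\ls kM$.

Discard the segments that are first or last on their walk, change $\psi$-interval, or have $\lambda$-length above $1/12$. They weigh $O(\epsilon kM)$. For remaining segments $p,q$ in one cell, call $q$ \emph{close} to $p$ if a path of length at most $1/4$, without interior gates, runs from the start of $p$ to the end of $q$. By~\eqref{eq:dual}, such a pair has $\pi\ge1/2$. Discard each $p$ whose close segments weigh more than $\sigma$. This removes weight at most $2\epsilon kM$. By the choice of $\epsilon$, the remaining segments still have $\omega$-weight $\gs kM\tau$.

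In each cell apply Lemma~\ref{lem:labels}, with unit length $1/12$ and with the starts of the remaining segments as $S$. For some outcome, the label classes $W$ satisfy $\sum b(W)\ls kM$. All remaining segments that meet one class are close to one segment, so they weigh at most $\sigma$.

Let $z(W)$ be the $\omega$-weight of the remaining segments on edges inside $W$. Then $z(W)\le\sigma\tau$ and $\sum z(W)\gs kM\tau$. Some class therefore has $z(W)>0$ and $z(W)\gs\tau b(W)$, which implies $b(W)\ls\sigma$. The hidden factors do not depend on $\sigma$ or $\tau$. Choose $\sigma\gs n$ small enough that $b(W)\le n/2$, and $\tau$ large enough that $z(W)>4b(W)$. This contradicts Lemma~\ref{lem:partition}(ii).
\end{proof}

The load of $Z$ need not be bounded in terms of $k$. To show that repeated rerouting terminates quickly, we measure progress by separators instead.

\begin{proposition}[Shallow or marked]\label{prop:dichotomy}
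Let $c$ be a base flow, let $n,L$ be large, and let $\gamma\gs1$. Assume one of the following.
\begin{enumerate}[label=(\roman*)]
\item $c$ is the sum of two base flows, each of value $\gs k$.
\item $c$ supports a set $T$ with $|T|\gs k$.
\end{enumerate}
Then there is a $(\sigma,M)$-marked flow $\ls c$ with $\sigma\gs n$ and $M\gs L$, or there is an $(n,L)$-shallow base flow $c'\ls c$. In case (i), $c'$ is the sum of two flows with the starts and ends of the given ones, except that a fraction at most $\gamma$ is dropped. In case (ii), the marked flow starts and ends in $T$, and $c'$ supports a subset of $T$ of size $\gs k$.
\end{proposition}
\begin{proof}
We perform $O((\log k)^{1/3})$ iterations, stopping if Lemma~\ref{lem:reroute} gives a marked flow. An iteration takes the partition of Lemma~\ref{lem:partition} for the current $c$ and produces a new flow $c'$.

In case (i), reroute each of the two flows. In case (ii), play the mixing game with every layer equal to $T$. The product flow supplies each requested plan. Reroute it by Lemma~\ref{lem:reroute}, and complete the dropped part by fake transitions. Let $c'$ be the sum of the rerouted flows, and shrink $T$ to the points that are good at both ends. By Lemma~\ref{lem:game}, the new $T$ has a product flow that is $O(c')$. Before the first iteration, play one game without rerouting. This makes all flows start and end in $T$, and makes the product flow $O(c)$ from the outset.

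In both cases, for some $\kappa=\polylog k$,
\begin{equation}\label{eq:step}
 c'\le\kappa c,\qquad c'\le\kappa\rho c\ \text{ on $Z$, except on edges of total $c'$-load at most $\kappa kL$.}
\end{equation}
By integrality of minimum-cost flows, we may choose $c'$ with unit $\rho b_0/2$. Over all iterations the unit stays $k^{-O(1)}$, and polylogarithmic losses multiply to $k^{o(1)}$.

Say that $c$ is \emph{$s$-narrow} if there is an edge set $Y$ of load $\ls kL$ with this property. For every vertex weighting, there is a partition whose classes are $n$-small or have at most half the weight, and whose crossing edges outside $Y$ have load at most $s$.

Initially $c$ is $k^{O(1)}$-narrow, with $Y=\emptyset$. To see this, make the vertices of a balanced separator singletons, and divide a topological order of the remaining strong components into three intervals. Between visits to the separator, a walk changes interval at most twice. We now show that an iteration multiplies $s$ by $\rho\polylog k$, while the hidden factors grow by $\polylog k$.

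First we trim each part $X$, as in~\cite{SW19}. Let $y_X$ be the load of the edges of $Y$ inside $X$. For $U\subseteq X$, let $d(U)$ be the load outside $Y$ between $U$ and $X\setminus U$. If $y_X\ge\alpha b(X)/100$, put $U_X=X$. Otherwise let $U_X$ maximize $\frac\alpha4b_X(U)-d(U)$ subject to $b_X(U)\le\frac23b(X)$. Lemma~\ref{lem:partition}(i) then gives $b_X(U_X)\le4y_X/\alpha$. Call the boundary of $X$ outside $U_X$ \emph{live}. If $W\subseteq X$ has at most half the live boundary, maximality gives
\begin{equation}\label{eq:live}
 d(W)\ge d(U_X\cup W)-d(U_X)\ge\tfrac\alpha4\,b_X(W\setminus U_X).
\end{equation}
Let $Y'$ consist of the exceptional edges in~\eqref{eq:step} and the edges of $Z$ with an end in some $U_X$.

Given a weighting, spread the weight of each part proportionally over its live boundary, if it has any. A constant number of applications of $s$-narrowness gives classes that are small or have at most a quarter of the weight. Move each part into the class containing a majority of its live boundary. If there is no such class, make the part a class by itself; it is small. The weight of a class at most doubles. By~\eqref{eq:live}, the crossing edges outside $Y'$ now have $c$-load $O(s/\alpha)$. They lie in $Z$, so their $c'$-load is $O(\kappa\rho s/\alpha)$. Small classes stay small: applying the same majority rule to a containing set multiplies its boundary by $O(1/\alpha)$, by Lemma~\ref{lem:partition}(i).

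After the iterations the flow is $n$-narrow, and we deduce that it is shallow. Give a vertex set the weight of its boundary edges and of its incidences with $Y$. Starting from the whole vertex set, use narrowness to split any part that is not small and has weight above $10n$. A split adds at most $2n$ to the total weight. It decreases the sum of $(\text{weight}-4n)_+$ over the parts that are not small by at least $2n$. So the final parts are small and have total boundary $\ls kL$.
\end{proof}

\section{From marks to tubes}\label{sec:marks}

Put $R=k^{1/\log\log k}$. Consider a stationary Markov chain with $k^{O(1)}$ states and law $\pi$, having a state $\infty$ with $\pi(\infty)\le1/R$. For states $a,b$ at two specified times, let $G(a,b)$ be the probability of moving from $a$ to $b$ without visiting $\infty$, divided by $\pi(b)$. For a time interval $I$, write $G_I$ for this density at the ends of the random trajectory. All events below include the requirement that $\infty$ is avoided. If $J\subseteq I$, then summing first over the ends of $J$ gives $\E[G_I/G_J]\le1$. Therefore
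\begin{equation}\label{eq:mono}
 \Pr[G_I>\lambda G_J]\le1/\lambda .
\end{equation}

\begin{lemma}[Stable windows]\label{lem:stable}
There is $t\le\polylog k$ such that, with probability at least $1/\polylog k$, the states $v_0,\dots,v_4$ at times $0,t,\dots,4t$ satisfy $G(v_i,v_{i+1})\le R\,G(v_0,v_4)$ for $0\le i\le3$.
\end{lemma}
\begin{proof}
Take an interval of length $4^h$, where $h$ is a large constant times $\log\log k$. With probability $1-o(1)$, it avoids $\infty$ and all its subintervals have density between $1/R$ and $k^{O(1)}$. While some quarter has more than $R$ times the density of the current interval, pass to that quarter. This stops before length one. There are only $\polylog k$ intervals at which it can stop.
\end{proof}

\subsection{Junctions}
Fix a $(\sigma,M)$-marked flow $\mu$ with $M$ large. Also fix a set of edges of total load $\ls kN$. The \emph{cost} of a walk is the number of times it uses them.

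Cut the walks at the starts and at the ends of marks, and reglue the pieces independently. Loads and marks are unchanged. The successive starting gates of marks, closed up through $\infty$, now form a Markov chain with stationary measure $x(a)=y(a,\cdot)$. Given the start of a mark, its end lies on one level and has law $\ls y(\cdot,b)/\sigma$. This gives the following fact and its time reversal.
\begin{quote}
(F) Given any state, the walk from the next state onward has expected load $\ls\mu/\sigma$, and visits each state $b$ with probability $\ls x(b)/\sigma$.
\end{quote}

A continuation from a state is \emph{economical} if each initial part that ends at a state costs at most $\tau$ times its gain in level. On a fixed walk, a greedy covering by disjoint violating intervals shows that at most $\text{cost}/\tau$ states have continuations that are not economical. By Markov's inequality, for some $\tau\ls N/M$, all but a $1/R$ fraction of the states are \emph{typical} in the following sense. The continuation is economical with probability at least $1-1/R$. The preceding and following $2t$ steps have expected cost $\ls N/M$, where $t$ is given by Lemma~\ref{lem:stable}. The whole past and future have expected cost $\ls N$.

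With a uniformly random phase, cut each walk into windows of $4t$ steps. The \emph{junction} of a window $v_0,\dots,v_4$ is the pair $H=(v_1,v_3)$.

\begin{lemma}[Junctions]\label{lem:junction}
Some junctions $H$ can be assigned sets $A_H,B_H$ of typical states with the following properties. Call a window \emph{selected} if $v_0\in A_H$ and $v_4\in B_H$.
\begin{enumerate}[label=(\roman*)]
\item Selected windows have total weight $\gs kM$. Given $H$, each of the two conditions has probability at least $1/R$.
\item For all $a\in A_H$ and $b\in B_H$ there is a random walk $P_{ab}$ from $a$ to $b$. Its first half has law $\ls$ that of $2t$ forward steps from $a$, and its second half has law $\ls$ that of $2t$ backward steps from $b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $D=G(v_1,v_3)$. Given $H$, the states $v_0,v_2,v_4$ are independent, and $v_2$ has law $\beta(m)=\pi(m)G(v_1,m)G(m,v_3)/D$. Define
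\[
 C_H=\{m:\beta(m)\le R^4D\pi(m)\},\qquad
 A_H=\bigl\{a\text{ typical}:\beta\{m:G(a,m)<D/R^5\}\le1/(3R)\bigr\},
\]
and define $B_H$ symmetrically.

Consider the event in Lemma~\ref{lem:stable}. Outside probability $O(1/R)$, inequality~\eqref{eq:mono} gives $D/R^2\le G(v_0,v_4)\le RD$ and $G(v_0,v_3)\ge D/R^3$. In particular, $v_2\in C_H$. By~\eqref{eq:mono}, the inequalities $G(v_0,v_3)\ge D/R^3$ and $G(v_0,v_2)<D/R^5$ hold together with probability at most $R^{-2}$. By conditional independence, $v_0\in A_H$ outside further probability $O(1/R)$. Likewise $v_4\in B_H$.

Discard each $H$ for which one of $A_H,B_H,C_H$ has conditional probability below $1/R$. This loses $O(1/R)$ more, and proves (i).

For (ii), draw $m$ from $\beta$ conditioned on $m\in C_H$ and $G(a,m),G(m,b)\ge D/R^5$. The condition has probability at least $1/(3R)$. So $m$ has probability at most $3R^{10}\pi(m)\min\{G(a,m),G(m,b)\}$. Join $a$ to $m$, and $m$ to $b$, by the conditioned chain.
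\end{proof}

\subsection{Chains}
A \emph{chain of strength $\sigma$} is a sequence of random walks, called \emph{links}, with three properties.
\begin{enumerate}[label=(C\arabic*)]
\item Each link visits each vertex with probability $\ls1/\sigma$. There are $k^{O(1)}$ links and possible link ends.
\item For possible values $p,q$ of consecutive links, there is a random walk from the end of $p$ to the start of $q$. It visits $v$ with probability at most $f_p(v)+f'_q(v)$, where $\E f_p(v),\E f'_q(v)\ls1/\sigma$.
\item Let $Q_i$ be the union of the possible values of link $i$ and of the walks joining it to link $i+1$. Then $Q_i$ and $Q_j$ are disjoint when $|i-j|\ge3$.
\end{enumerate}
A \emph{cyclic} chain has cyclic indices. A \emph{random route} consists of independent links and the random walks joining them.

\begin{lemma}\label{lem:long}
The support of $\mu$ contains a chain of strength $\sigma$ and length $\gs M$, running from starts of $\mu$ to ends of $\mu$. Its random route has expected cost $\ls N$.
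\end{lemma}
\begin{proof}
For $H=(v_1,v_3)$ and $H'=(v_1',v_3')$, write $H\to H'$ if some random walk from $B_H$ to $A_{H'}$ has the following properties. It lies strictly between the levels of $v_3$ and $v_1'$. It satisfies the two bounds in (F). Its cost is at most $\tau$ times the difference of these levels.

We claim that any class of junctions whose selected windows weigh at least $R|\mu|$ contains a pair $H\to H'$. The successive selected junctions from this class form a Markov chain, because selection imposes separate conditions on the past and the future. Apply Lemma~\ref{lem:stable} to this chain, and call its five states $H_0,\dots,H_4$. Require also that the continuation from the end of the first window is economical. This loses probability at most $1/R$. Fix $H_0=H$ and $H_4=H'$ so that the resulting event has conditional probability at least $1/\polylog k$, and condition on the event.

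Conditioning on $H_4$ multiplies the forward law up to $H_3$ by $G(H_3,H')/G(H,H')\le R$. Similarly, the part after $H_1$ is dominated by the backward law from $H'$. These parts cover the walk between the two windows. Fact (F) and Lemma~\ref{lem:junction}(i) now prove the claim.

The relation is acyclic. Class the junctions by the length of a longest directed path ending at them. No class contains a related pair, so there are $\gs M$ classes. Take a longest path. Precede it by the backward walk from its first selected window, and follow it by the forward walk from its last.

Join the links by the walks $P_{ab}$. The link ends have laws $\ls x/\sigma$, and $2t$ steps started from the measure $x$ have load at most $2t\mu$. This gives (C2), and the levels give (C3). The links cost $\ls N$ in total, and each of the $O(M)$ joining walks has expected cost $\ls N/M$.
\end{proof}

\begin{lemma}\label{lem:chain}
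Let $\sigma$ be large. A chain of strength $\sigma$ and length $r\ge\log^2k$ contains a tube of width $\gs\sigma$ and length $\Omega(r/\log k)$, from starts of its first link to ends of its last. A cyclic chain contains such a ring. If a vertex partition has $k^{O(1)}$ crossing edges, and a random route crosses $\ls N$ times in expectation, then the tube can be chosen to meet $\ls\sigma(N+r)$ parts.
\end{lemma}
\begin{proof}
Work first in disjoint copies of the $Q_i$, joined by forward edges at link ends. Each copy is a union of \emph{cells}, namely its intersections with the parts, and its crossing edges. Cells meet only in $k^{O(1)}$ terminals, among which we include all possible link ends. Apply (E2) in each cell. Let $V^*$ consist of the terminals and the resulting sets. In any union of cells, a minimum separator between terminal sets can be chosen in $V^*$, by replacing it cell by cell.

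Let $w$ be a power of two with $w=\Theta(\sigma)$. Sample $w$ independent values of each link. Join consecutive samples by independent walks from (C2), following the layers of repeated Bene\v{s} networks. Two applications of Chernoff's bound show that the sampled walks have congestion $\ls1$ on $V^*$. With constant probability they also meet $\ls\sigma(N+r)$ parts. Keep the cells that they visit. By Menger's theorem and the choice of $V^*$, the two ends of any group of $\Theta(\log k)$ copies containing a full network are $\alpha$-linked, with $\alpha\gs1$. By (C3), this remains true in the original digraph.

It remains to separate the groups. Use every second group as a buffer. Integral flow through its two halves gives linkages $\mathcal P,\mathcal Q$ of size $\gs w$, one in each half, with the ends of $\mathcal P$ equal to the starts of $\mathcal Q$. We uncross them as in Pym's theorem. Form a bipartite multigraph on these paths, with an edge for each common vertex. Let paths of $\mathcal P$ prefer early vertices and paths of $\mathcal Q$ late ones. A stable matching is maximal, so it covers at least half of each linkage. By stability, switching at the matched vertices gives disjoint paths.

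Add the prefixes of these paths to the preceding group and the suffixes to the following group. The enlarged groups are disjoint, and form an $\alpha$-linked tube or ring with $\alpha\gs1$. Apply Lemma~\ref{lem:boost}.
\end{proof}

\section{Bundling a shallow flow}\label{sec:bundle}

A small random sample of the paths of a flow may meet almost all other paths. We need a sample whose paths travel together.

\begin{lemma}[Bundling]\label{lem:bundle}
Let $\Lambda=k^\theta$ for a fixed $\theta>0$, and let $\gamma\gs1$. Let $c$ be a base flow with a partition into $s$-small parts of total boundary $\ls k$. Let $\mu$ be a flow on the real edges used by $c$, with $k^{O(1)}$ endpoints, whose value and total load between parts are $\ls k$. Assign the starts of its walks to $K\le k/(s\Lambda^2)$ groups, and likewise the ends. Then there is a random flow $\mu^*$ inside a random vertex set $U$ such that:
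\begin{enumerate}[label=(\roman*)]
\item $\E\mu^*\ls\mu+c$ and $\mu^*\ls\Lambda^5(\mu+c)$; on the terminal edges of each group, these bounds hold without $c$;
\item $\E b(U)\ls k/\Lambda$;
\item the weights of the groups change by at most $\gamma k$ in total, in expectation.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Forming clusters.}
Cut the walks into segments at the edges between parts. A \emph{family} is a set of segments, of weights $m_i$ and total weight $m$, inside a vertex set $X$. Initially there is one family per part.

Process a family as follows, with a small parameter $\delta\gs1$. Keep weight $z_i$ on segment $i$, and route weight $u(i,j)$ inside $X$ from the start of $i$ to the end of $j$. Maximize $|u|+(1-\delta)|z|$ subject to
\[
 u(i,\cdot)+z_i\le m_i,\quad u(\cdot,i)+z_i\le m_i,\quad
 u(i,j)\le\Lambda m_im_j/m,\quad u\le(\mu+c)/\delta .
\]
The last constraint bounds the loads on real edges. The optimum lies in $[(1-\delta)m,m]$, so at most $\delta m$ weight is lost. The walks of $u$ form a \emph{cluster} with parameters $(X,m)$.

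Let $\alpha_i,\beta_j,\pi_{ij}$ and the edge lengths $\lambda$ be optimal dual variables. Then $\alpha_i+\beta_i\ge1-\delta$, with equality if $z_i>0$. Moreover,
\[
 \alpha_i+\beta_j+\pi_{ij}+d_\lambda(i,j)\ge1,\qquad
 \frac\Lambda m\sum\pi_{ij}m_im_j+\frac1\delta\sum\lambda\,(\mu+c)\le\delta m,
\]
where $d_\lambda(i,j)$ is the distance from the start of $i$ to the end of $j$. Class the kept segments by intervals of $\alpha_i$ of length $\delta/4$. Within a class, $d_\lambda(i,j)\le\delta/2$ implies $\pi_{ij}\ge\delta/4$. After discarding weight $O(\delta m)$, every segment therefore has length at most $\delta/8$, and is within distance $\delta/2$ of weight at most $4m/(\delta\Lambda)$ in its class.

For each class, apply Lemma~\ref{lem:labels} in $X$, with unit $\delta/8$ and with the starts of its segments as $S$. Discard weight $\delta m$ so that each segment changes label $\ls1$ times. Cut the segments at these changes. The pieces with a given class and label form a new family, of weight $\ls m/\Lambda$. For a suitable outcome, the new vertex sets have total boundary $\ls b(X)+m$.

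Repeat for $O(1/\theta)$ generations, choosing $\delta$ in each so that the loss is much smaller than $\gamma k$. Summed over all families, both $m$ and $b(X)$ are $\ls k$, and every vertex lies in $\ls1$ of their sets. Now discard each cluster or unprocessed family with $m<\delta' b(X)$, for a small $\delta'\gs1$. Since $b(X)\ge b_0$, this removes all unprocessed families.

Glue the cluster segments into walks from starts of $\mu$ to ends of $\mu$. This loses at most the total weight discarded. Discard the walks with more than $N$ segments, for a suitable $N\ls1$. Make a separate copy of each cluster for each position on a walk.

A cluster $C$ has measures $p_C$ and $q_C$ of mass $m_C$ on the entering and leaving edges of its family. Its weight from $a$ to $b$ is at most $\Lambda p_C(a)q_C(b)/m_C$. With a further small loss, discard walks until the weight entering $C$ at each $a$ is zero or $\gs p_C(a)$, and likewise for leaving edges. Reglue the segments independently at each edge and position. The resulting flow is Markov and has load $\ls\mu+c$. Given the edge by which a walk leaves $C$, its entering edge has law $\ls\Lambda p_C/m_C$, and symmetrically.

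\emph{Sampling.}
Each cluster lies in a set of boundary $b_C\ls s$, where $b_C\le b(X)\ls m_C$. Process the clusters in decreasing order of $t_C=\Lambda b_C$. Let $L_C$ denote the current weight through $C$. If $0<L_C<t_C$, call $C$ \emph{boosted}, and multiply all walks through it by
\[
 W_C=\begin{cases}t_C/L_C&\text{with probability }L_C/t_C,\\0&\text{otherwise.}\end{cases}
\]
For other clusters put $W_C=1$. Every product of distinct factors $W_C$ has mean one. Thus $C$ survives with probability at most $m_C/t_C$. Taking for $U$ the union of the sets of the surviving clusters gives (ii).

Processing $C$ adds to the weight of any set of walks a conditional variance of at most $t_C$ times its weight through $C$. So a group of initial weight $m$ has final variance $\ls\Lambda sm$. The expected total change is $\ls\sqrt{K\Lambda sk}\le k/\sqrt\Lambda$. Since later clusters have smaller thresholds, the same estimate gives $\E[L_C^2;\,C\text{ boosted}]\le(N+1)t_Cm_C$ at the end.

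\emph{Restoring the congestion bound.}
For an entering edge $a$ of $C$, let $Z^-(a)$ be the average, over the pasts of the walks entering there, of the product of the earlier factors $W$. Define $Z^+(b)$ for leaving edges symmetrically. By the Markov property, a segment from $a$ to $b$ is multiplied by $Z^-(a)W_CZ^+(b)$. Let $I_C$ and $O_C$ be the averages of $Z^-$ and $Z^+$ under $p_C$ and $q_C$.

For a small $\xi\gs1$, delete all walks through each boosted cluster with
\[
 L_C>t_C/\xi\qquad\text{or}\qquad L_C<\xi\,m_CW_C\max\{1,I_C,O_C\}.
\]
The variables $W_C$, $W_CI_C$, and $W_CO_C$ have mean at most one. Together with the second-moment bound, this limits the expected loss to $\xi(N+4)\sum m_C$, which gives (iii).

For every remaining boosted cluster, these three variables are $\ls\Lambda$. Deletions only decrease $Z^\pm$. Conditioning on the last boosted cluster $C'$ in the past, and on the edge leaving it, bounds $Z^-$ by $1$ or by a quantity $\ls\Lambda W_{C'}I_{C'}\ls\Lambda^2$. The same holds for $Z^+$, which proves (i).
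\end{proof}

\section{A ring of almost linear width}\label{sec:ring}

\begin{lemma}[Closing a short tube]\label{lem:close}
Suppose a tube has large width $w$ and length at least $\log^3w$, and the host digraph has $w$ disjoint paths from its last outputs to its first inputs. Then the host has an $\Omega(1)$-linked ring of width $\Omega(w)$ and length two.
\end{lemma}
\begin{proof}
Subdivide connectors to obtain sets $I_0,\dots,I_{20}$ of size $w$, evenly spaced in the tube. By the proof of Lemma~\ref{lem:game}, consecutive sets are joined inside the tube by product flows of congestion at most $4$. We use the following observation. If two consecutive product flows each lose at most $7\%$ of their weight, then at least $3/4$ of the vertices at each outer end retain $2/3$ of their flow. Call them good. The two sets of good vertices are $\Omega(1)$-linked by the remaining walks.

Put $r=w/10^6$. In the host, send a flow of value $r$ and congestion at most one from the uniform measure on $I_{20}$ to that on $I_0$. Minimize its total load on edges outside the tube, and call it the return flow. Duality assigns each vertex an interval $[\varphi^-(v),\varphi^+(v)]$, which is a single point unless $v$ is saturated. The potential is nondecreasing along return paths, and increases by one on their edges outside the tube. It does not increase along any edge of the tube.

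For a generic threshold $\vartheta$, every vertex is \emph{low}, \emph{high}, or straddles $\vartheta$. At most $r$ vertices straddle it, and a tube path from a low vertex to a high one meets such a vertex. Hence, if $I_i$ has at least $w/100$ low vertices, then $I_{i+1}$ has at least $0.99w$. The sets with fewer than $w/100$ low vertices thus form an initial segment. Its length $i(\vartheta)$ decreases from $21$ to $0$ as $\vartheta$ increases.

Suppose $3\le i(\vartheta)\le17$ for some $\vartheta$. The good vertices of $I_0$ and $I_2$ are linked through high vertices, and those of $I_{18}$ and $I_{20}$ through low vertices. There are $\Omega(w)$ disjoint tube paths from the good part of $I_2$ to that of $I_{18}$ that avoid straddling vertices. The return flow gives $\Omega(w)$ disjoint paths from the good part of $I_{20}$ to that of $I_0$. Each of these paths changes sides once. So the high and low vertices form the two rounds.

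Otherwise $i(\vartheta)$ jumps from at least $18$ to at most $2$ at one value. Let $W$ be the set of vertices whose interval is exactly this value. It contains $97\%$ of each of $I_3,\dots,I_{17}$. A tube path with ends in $W$ stays in $W$ unless it meets a fixed set of at most $2r$ vertices. A return path meets $W$ in a single forward tube path, if at all.

Let $X$ and $X'$ be the parts of $W$ in the tube between $I_4,I_6$ and between $I_9,I_{11}$. In each, the good inputs and outputs are $\Omega(1)$-linked. Every return path avoids $X$, avoids $X'$, or reaches $I_7$ before meeting $X'$; in the last case, stop it there. So half the return flow avoids one of the two sets. Make that set the first round and its complement the second. Outside the first round, any of its outputs spread by product flows to $I_{20}$, return, and continue by product flows to any equally large set of its inputs. The loss and the congestion are constant.
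\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Let $\Lambda=k^\theta$ for a small fixed $\theta$. By (E1) and the mixing game, there is a base flow supporting a set $T$ of size $\gs k$ that is well-linked to itself. Apply Proposition~\ref{prop:dichotomy}(ii) successively with $n=k/\Lambda^3,k/\Lambda^4,\dots$. Each time use a value $L=k^{o(1)}$ that is large relative to all preceding losses, and continue with the shallow flow. Stop on obtaining a marked flow, or a shallow flow with $n\le\Lambda^2$.

\emph{Case 1: the first outcome is shallow.}
Let $c$ be the last shallow flow, with parameter $s\le k/\Lambda^3$, and let $T$ be the set it supports. If the next step gave a marked flow $\mu$, apply Lemma~\ref{lem:junction} to it, charging for the edges between the $s$-small parts. Since $M$ is large, every $P_{ab}$ has cost zero with probability at least $1/2$. Condition on this, so that each junction lies in one part.

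Draw junctions according to the weights of the selected windows. Give a junction the conditional laws of $v_0$ and $v_4$ as its entry and exit laws. By (F), these are $\ls\Lambda x/s$, and their averages over the junction are $\ls x/k$. If we stopped with $s\le\Lambda^2$, use uniformly random vertices of $T$ as trivial junctions instead. The bounds below are then immediate.

Let $K$ be the largest even integer at most $k/(s\Lambda^2)$, and let $r=\lceil\log^5k\rceil$. Draw independent families $\mathcal H_1,\dots,\mathcal H_r$ of $K$ junctions each, indexed cyclically. Give each junction mass $k/K$.

Mass can be moved from any half of one family to all of another, or of the same one. Follow the chain of $\mu$ forward from the exit laws to $T$, use the product flow twice, and finish along the backward chain from the entry laws. By Chernoff's bound at the gates, with high probability all such flows have load $\ls\Lambda^{O(1)}c$. For a fixed pair of families, they are dominated by one flow of expected load $\ls c$. So, with high probability, they also satisfy the hypotheses of Lemma~\ref{lem:bundle}, with the junctions as groups.

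Construct \emph{stage $i$} as follows. Make one arbitrary move from $\mathcal H_i$ to itself. Then play the mixing game with layers $\mathcal H_i,\dots,\mathcal H_i,\mathcal H_{i+1}$. Supply each plan by bundling the flow just described. Trim excess mass, and fill any deficit with fake transitions. For a small enough $\gamma\gs1$, the expected fake fraction over all stages is $o(1)$.

Stage $i$ and its junctions lie in a set $U_i$ with $\E b(U_i)\ls k/\Lambda+Ks\ls k/\Lambda$. Nonconsecutive stages are independent. Let $U$ be the union of the $U_j$ with $|i-j|\ge2$. Delete from stage $i$ each walk that meets $U$. For nontrivial junctions, also delete a walk if the $2t$ steps of the chain after its end, or before its start, meet $U$ with probability above $\Lambda^{-1/2}$. By independence and Lemma~\ref{lem:bundle}(i), the expected deleted weight is $\ls k/\sqrt\Lambda$. Count it as fake. Each remaining passage $P_{ab}$ can now be conditioned to avoid the $U_j$ with $|i-j|\ge3$, at the price of a factor two.

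Fix an outcome with small fake mass in all stages. Let link $i$ be a random walk of the first move of stage $i$, conditioned to start at a good end of game $i-1$ and to finish at a good start of game $i$. Lemma~\ref{lem:game} and the passages $P_{ab}$ join any values of consecutive links. All bundled flows, and all junction passages taken together, have load $\ls\Lambda^{O(1)}c$. We therefore have a cyclic chain of strength $k/\Lambda^{O(1)}$, and Lemma~\ref{lem:chain} gives the ring.

\emph{Case 2: the first outcome is marked.}
Lemmas~\ref{lem:long} and~\ref{lem:chain} give a tube of width $\gs k/\Lambda^3$ and large length, with ends in $T$. Lemma~\ref{lem:close} gives a ring with two rounds and width $k_1\gs k/\Lambda^3$. Place a subdivision vertex on each connector, obtaining sets $T_1,T_2$. The mixing game gives a base flow in this ring that supports most of $T_1$. Repeat the procedure inside the ring, with $k_1$ in place of $k$.

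If its first outcome is shallow, use Case 1. Otherwise, cut the marked flow at $T_1\cup T_2$. This destroys marks of weight $\ls k_1$. The passages through one of the two rounds retain half the remaining marks, so they form a marked flow. They contain a tube of width $\gs k_1/\Lambda^3$ and large length between $T_1$ and $T_2$. Close it through the other round.

In both cases the width is $k/\Lambda^{O(1)}$ with an absolute exponent. Choose $\theta$ small enough.
\end{proof}

\section{Parameter choices and the general-digraph construction}\label{sec:final}

In a ring of even width $k$, we can play the mixing game on consecutive rounds, using the sets of connectors as layers. Each plan is the average of two linkages.

\begin{lemma}[A router from shallow flows]\label{lem:router}
Suppose the plans of such a game are realized, apart from fake mass at most $k/200$, by an $(n,L)$-shallow flow in each round. If $k/(nL)$ is large, these rounds contain a $t$-router with $t\gs k/(nL)$. Moreover, for any disjoint ordered pairs of inputs, the routing can be chosen with disjoint jumps, one for each pair.
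\end{lemma}
\begin{proof}
The walks meeting a part $X$ have weight $\ls\min\{b(X),n\}$. Two independent trajectories therefore meet on their non-fake portions with probability $\ls\sum_Xn\,b(X)/k^2\ls nL/k$. Sample good inputs at random and discard those with many conflicts. We obtain $t\gs k/(nL)$ inputs such that the forward trajectory of each meets at most $10^{-6}$ of the others in expectation. Choose outputs symmetrically.

Given a bijection, independently draw the trajectory of Lemma~\ref{lem:game} for each pair. For each required jump, draw another trajectory from the start of its first path to the end of its second. The bad events are all intersections, except those between an extra trajectory and its own two paths. Each terminal is used at most twice, so the Local Lemma applies. Shorten the walks to paths. Each extra trajectory contains the required jump.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
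We may assume that $\varepsilon<1$ and that $g$ is sufficiently large. Put $\Lambda=g^{\varepsilon/10}$. Theorem~\ref{thm:ring} gives a ring of even width $k=\Theta(g^6\Lambda^5)$ and length at least $\log^3k$. Choose three disjoint arcs of rounds, each long enough for a mixing game, with unused rounds between them. In each move, we apply Proposition~\ref{prop:dichotomy}(i) to the two requested flows before choosing the next bisection. Dropped mass is fake, and we take $\gamma=\log^{-3}k$. By Lemmas~\ref{lem:long} and~\ref{lem:chain}, a marked outcome gives a tube of width $\gs n$ and length $\gs L$ between the inputs and outputs of its round.

\emph{A router for closing the wires.}
In the first arc use $n=g^2\Lambda$ and $L=g^3\Lambda$. If all outcomes are shallow, Lemma~\ref{lem:router} gives a $g$-router. Otherwise Proposition~\ref{prop:consumer}(b) gives the grid or a $g$-router. So we may assume that the first arc contains one.

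\emph{Choosing the length.}
In the other two arcs use $n=g\Lambda$, starting in each round with $L=g^4\Lambda$. If any such outcome is marked, its tube realizes the entire grid schedule by Proposition~\ref{prop:consumer}(a). Link its wires to both ends of the first router, and close each wire to itself.

Otherwise, in each round repeatedly divide $L$ by $\Lambda$ and apply the proposition to the current shallow flows. Stop when the outcome is marked, or when it is shallow with $L\le g^3$. Use the last shallow flows as the plans. Let $L$ now denote the largest of their length parameters over the two arcs. By Lemma~\ref{lem:router}, each arc contains a $t$-router with
\begin{equation}\label{eq:router}
 t\gs\frac{k}{nL}=\Omega\!\left(\frac{g^5\Lambda^4}{L}\right).
\end{equation}

If $L\le g^3$, then $t\ge4g^2$. Link the outputs of one router to its inputs through the rest of the ring. Choose the bijection so that $4g(g-1)$ of its paths form $g$ cycles, with one path for each end of each jump of the grid schedule, in order. The jumps supplied by Lemma~\ref{lem:router} complete the grid.

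\emph{Many tubes in series.}
If $L>g^3$, some round has an $(n,L)$-shallow flow $c$ and a $(\sigma,M)$-marked flow $\mu\ls c$, with $\sigma\gs n$ and $M\gs L/\Lambda$. Charge for the edges between the parts of the shallow partition. Lemmas~\ref{lem:long} and~\ref{lem:chain} give a tube of width $\gs n$ and length $\gs L/\Lambda$ that meets $\ls nL$ parts. The walks of $\mu$ that meet it weigh $\ls n^2L$.

By Proposition~\ref{prop:consumer}(a), such a tube realizes $\gs L/(\Lambda g^2)$ consecutive terms of the grid schedule. So $p\ls g^4\Lambda/L$ tubes suffice for the whole schedule. Construct them one at a time, deleting the walks of $\mu$ that meet each. The total deleted weight is
\[
 \ls pn^2L\ls g^6\Lambda^3=O(k/\Lambda^2).
\]
A walk has $O(M)$ marks, so almost all marks survive. By the observation after Definition~\ref{def:marked}, the remaining flow stays marked. We thus obtain $p$ disjoint tubes, each running from inputs to outputs of the round.

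Assign consecutive pieces of the schedule to these tubes. By~\eqref{eq:router}, the router in the other arc has at least $pg$ terminals. Link the ends of all wires to its inputs, and its outputs to their starts. Choose the bijection that joins wire $i$ of each tube to wire $i$ of the next, cyclically. We obtain $g$ disjoint cycles with the jumps of the grid schedule, and hence the cylindrical grid of order $g$.
\end{proof}

\section{The lower bound and the remaining gap}\label{sec:gap}

Doubling the edges of the large-girth examples of Robertson, Seymour, and Thomas~\cite{RST94} gives the known directed lower bound; see~\cite{CILNS26}. Thus
\[
 \Omega(g^2\log g)\ \le\ f(g)\ \le\ g^{6+o(1)}.
\]
We do not determine the true exponent. Our proof has two visible losses. Proposition~\ref{prop:consumer}(a) spends $g^2$ rounds on each jump. The final assembly joins two tubes by $g$ independent paths, rather than by one bundle that obstructs no more than a single path does. Reducing either loss is a natural route to a smaller exponent, and any exponent below six would also improve the undirected bound of~\cite{Haj26}.

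\begin{thebibliography}{99}\small
\bibitem{CILNS26} V.~Campos, A.~Ibiapina, R.~Lopes, R.~Nogueira, and I.~Sau. Toward a human-friendly proof of a polynomial bound for the Directed Grid Theorem. arXiv:2611.34710, 2026.
\bibitem{CC16} C.~Chekuri and J.~Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM} 63, 2016.
\bibitem{CKLRSV07} J.~Chen, R.~Kleinberg, L.~Lov\'asz, R.~Rajaraman, R.~Sundaram, and A.~Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. \emph{J. ACM} 54, 2007.
\bibitem{CT21} J.~Chuzhoy and Z.~Tan. Towards tight(er) bounds for the excluded grid theorem. \emph{J. Combin. Theory Ser. B} 146, 2021.
\bibitem{FP26} A Fixed Point Proof of the Directed Grid Theorem. Preprint, arXiv:2612.30023, 2026.
\bibitem{Haj26} M.~Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755, 2026.
\bibitem{HKMM24} M.~Hatzel, S.~Kreutzer, M.~G.~Milani, and I.~Muzi. Cycles of well-linked sets and an elementary bound for the directed grid theorem. \emph{FOCS}, 2024.
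\bibitem{JRST01} T.~Johnson, N.~Robertson, P.~Seymour, and R.~Thomas. Directed tree-width. \emph{J. Combin. Theory Ser. B} 82, 2001.
\bibitem{KK15} K.~Kawarabayashi and S.~Kreutzer. The directed grid theorem. \emph{STOC}, 2015.
\bibitem{KRV09} R.~Khandekar, S.~Rao, and U.~Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM} 56, 2009.
\bibitem{KMS84} D.~Kornhauser, G.~Miller, and P.~Spirakis. Coordinating pebble motion on graphs, the diameter of permutation groups, and applications. \emph{FOCS}, 1984.
\bibitem{KW20} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: new tools for kernelization. \emph{J. ACM} 67, 2020.
\bibitem{MPX13} G.~Miller, R.~Peng, and S.~C.~Xu. Parallel graph decompositions using random shifts. \emph{SPAA}, 2013.
\bibitem{Reed99} B.~Reed. Introducing directed tree width. \emph{Electron. Notes Discrete Math.} 3, 1999.
\bibitem{RRST96} B.~Reed, N.~Robertson, P.~Seymour, and R.~Thomas. Packing directed circuits. \emph{Combinatorica} 16, 1996.
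\bibitem{RW12} B.~Reed and D.~Wood. Polynomial treewidth forces a large grid-like-minor. \emph{European J. Combin.} 33, 2012.
\bibitem{RST94} N.~Robertson, P.~Seymour, and R.~Thomas. Quickly excluding a planar graph. \emph{J. Combin. Theory Ser. B} 62, 1994.
\bibitem{SW19} T.~Saranurak and D.~Wang. Expander decomposition and pruning: faster, stronger, and simpler. \emph{SODA}, 2019.
\bibitem{Wilson74} R.~M.~Wilson. Graph puzzles, homotopy, and the alternating group. \emph{J. Combin. Theory Ser. B} 16, 1974.
\end{thebibliography}

\end{document}
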